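# Growth of Sobolev norms and unbounded orbits for the periodic generalized KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Sobolev norms do grow for the non-integrable equations $u_t+u_{xxx}=\pm\partial_x(u^p)$ on the circle. For $p=4$ and $\frac12\le s<\frac8{15}$, a generic mean-zero solution is unbounded in $H^s$. For every $p\ge4$ there are smooth solutions that start arbitrarily small in $H^s$ and become arbitrarily large. This holds for every positive $s\neq1$ when $p$ is even, and for $s>(3p+5)/4$ when $p$ is odd. For $p=4$, the exponent $(s-1)/2$ cannot be lowered in growth bounds that are uniform on $H^1$ balls.

## 1. Introduction

Consider real solutions of
$$u_t+u_{xxx}=\pm\,\partial_x(u^p),\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z. \tag{1}$$
We write $\langle g\rangle$ for the mean of $g$ and set $\|g\|_{H^s}^2=\sum\max(1,|k|)^{2s}|\hat g(k)|^2$. The space of real mean-zero $H^s$ functions is $H^s_0$, and $\mathcal L=\partial_t+\partial_x^3$.

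### Previous results

For $p=2,3$ the equation is integrable, and each $H^k$ norm is bounded for all time in terms of its initial value. For KdV this is also known at fractional regularities below $H^1$ [KVZ].

For $p\ge4$ the known results are upper bounds, in the line of work begun by Bourgain [B2]. Assuming the $H^1$ norm stays bounded, Staffilani [S] proved $\|u(t)\|_{H^s}\lesssim t^{2s}$, and Oh and Stefanov [OS] proved the bound $t^{s-1+}$. The best bound, $t^{(s-1)/2+}$ for integer $s$, is due to Planchon, Tzvetkov and Visciglia [PTV]. They treat defocusing odd powers, with a constant uniform on $H^1$ balls, and note that their arguments extend to the other cases. They also pose the problem of constructing solutions whose high Sobolev norms are unbounded. Bernier and Grébert [BG] proved long-time stability of typical small solutions for non-degenerate nonlinearities. The quartic equation is globally well posed in $H^s$ for $s\ge\frac12$ [I1, BW].

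To my knowledge, no earlier result excludes, for small solutions of (1) with any $p\ge4$, the uniform bounds of the integrable cases.

For cubic NLS on $\mathbb T^2$, arbitrarily large finite growth was proved in [I2], and below the energy space in [GHHMP]. Chen recently constructed unbounded orbits for that equation [C1], answering a question of Bourgain, and for the half-wave equation [C2]. The construction in [C1] relies on the integrable one-dimensional NLS contained in the two-dimensional equation. Other one-dimensional results concern the Szegő equation [GG], water waves [LMMT], and equations that change with the prescribed growth [G].

### New results

**Theorem 1.** *Let $p=4$ and $\frac12\le s<\frac8{15}$. For all initial data in a dense $G_\delta$ subset of $H^s_0$, the solution of (1) satisfies*
$$\limsup_{t\to+\infty}\|u(t)\|_{H^s}=\infty .$$

**Theorem 2.** *Let $p\ge4$, with either sign in (1). Assume that*

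- *$p$ is even, $s>0$ and $s\ne1$; or*
- *$p$ is odd and $s>(3p+5)/4$.*

*Then for all $\delta,K>0$ there are a global smooth mean-zero solution $u$ and a time $T>0$ such that*
$$\|u(0)\|_{H^s}<\delta,\qquad \|u(T)\|_{H^s}>K .$$

Thus uniform bounds for all $H^k$ norms hold exactly when $p\le3$. For even $p\ge4$, the only $H^s$ norms with $s\geq0$ that are a priori bounded for small data are those controlled by mass and energy.

**Theorem 3.** *Let $p=4$, $s>1$ and $0\le\beta<(s-1)/2$. There is no constant $C$ such that*
$$\|u(t)\|_{H^s}\le C\big(\|u(0)\|_{H^s}+(1+t)^\beta\big)$$
*for all $t\ge0$ and all smooth solutions with $\|u(0)\|_{H^1}\le1$.*

The unbounded orbits of Theorem 1 lie below the energy space. I do not construct a single orbit unbounded in $H^s$ with $s>1$, and that form of the question in [PTV] remains open.

### Method

As in [I2], we use a finite set of frequencies on which the resonant dynamics closes. Equation (1) has no nontrivial four-wave resonances, so we build the set from products of generic rational points of the cone $\sum\zeta_i=\sum\zeta_i^3=0$ (Section 2).

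For even $p$, a chain of complete transfers splits a narrow band of waves into much lower and much higher frequencies (Section 3). For odd $p$, nonlinear frequency shifts obstruct this. We instead use low modes to drive a weak wave up a long ladder of frequencies (Section 4).

For Theorem 1 we show that a high-frequency transfer survives on top of an *arbitrary* trigonometric polynomial, whose own evolution we cannot describe (Section 5). Passing from such a statement to unbounded orbits by Baire's theorem is an idea of Hani [H]; see also [GG].

## 2. The resonant system

### Frequencies without accidental resonances

Let $\mathsf H=\{\zeta\in\mathbb R^{p+1}:\zeta_0+\dots+\zeta_p=0\}$, and let $F=\sum\zeta_i^3$ on $\mathsf H$. Let $\mathcal C$ be the smooth part of the cone $F=0$, consisting of the points where the $\zeta_i^2$ are not all equal.

Given $(\zeta^{(1)},\dots,\zeta^{(n)})\in\mathcal C^n$ and a word $\sigma\in\{0,\dots,p\}^n$, put
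$$\lambda_\sigma=\zeta^{(1)}_{\sigma_1}\cdots\zeta^{(n)}_{\sigma_n}.$$
A *line* is a set of $p+1$ words that agree except in one position. Both $\lambda_\sigma$ and $\lambda_\sigma^3$ sum to zero over each line.

**Lemma 4.** *Let $D\ge p+1$. A dense set of rational points of $\mathcal C^n$ has the following property. For all integers $c_\sigma$ with $\sum|c_\sigma|\le D$, the numbers $\ell=\sum c_\sigma\lambda_\sigma$ and $\omega=\sum c_\sigma\lambda_\sigma^3$ satisfy:*

*(a) $\ell=0$ if and only if $\omega=0$;*

*(b) if $\omega=\ell^3$, then $\ell=0$ or $\ell=\pm\lambda_\sigma$ for some $\sigma$;*

*(c) if $\ell=0$ and $0<\sum|c_\sigma|\le p+1$, then $\pm c$ is the indicator function of a line.*

*Proof.* The complex projective hypersurface $F=0$ has dimension $p-2\ge2$ and finitely many singular points, so $F$ is irreducible. A polynomial on $\mathsf H$ that vanishes on a nonempty open subset of $\mathcal C$ is therefore a multiple of $F$. Hence a polynomial function on $\mathcal C^n$ either vanishes identically or has a nowhere dense zero set.

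To see that rational points are dense, use the coordinates $S_i=\zeta_0+\dots+\zeta_{i-1}$, $1\le i\le p$. As in [OS],
$$F=-3\sum_{i=1}^{p-1}S_iS_{i+1}(S_{i+1}-S_i).$$
Write $F=F_1+F_2$, where $F_j\neq0$ has degree $j$ in the odd-indexed variables. Points with $F_2\ne0$ are dense in $\mathcal C$. Approximate such a point by a rational point of $\mathsf H$, and multiply its odd-indexed coordinates by $-F_1/F_2\approx1$. The result is a nearby rational point of $\mathcal C$.

Only finitely many $c$ occur. It thus suffices to prove (a)–(c) when the equalities are identities of functions on $\mathcal C^n$.

Suppose first that a linear form $\ell=\sum_{i=1}^p l_i\zeta_i$ satisfies $\ell^3=\sum_{i=0}^p c_i\zeta_i^3$ on $\mathcal C$. After subtracting a common constant from the $c_i$, this holds on $\mathsf H$. Differentiating in $\zeta_i$ and $\zeta_j$, with $1\le i<j\le p$, gives $l_il_j\ell=c_0\zeta_0$. So $\ell$ is a multiple of one of $\zeta_0,\dots,\zeta_p$. The case $\ell=0$ shows that the only linear relation among the $\zeta_i^3$ on $\mathcal C$ is that their sum vanishes. The same is true of the $\zeta_i$. Taking tensor products proves (a), even for real $c$.

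For (b), freeze all variables except $\zeta^{(i)}$. Then $\ell$ is a multiple of some $\zeta^{(i)}_k$. For each $k$ this is a polynomial condition on the frozen variables, so a single $k=\sigma_i$ works for all their values. By multilinearity, $\ell=t\lambda_\sigma$ with $t$ constant. By (a), $\omega=t\lambda_\sigma^3$. Hence $t^3=t$.

For (c), we show by induction on $n$ that a nonzero relation supported on at most $p+1$ words is a multiple of a line. For $n=0$ there is no relation. Write $\ell=\sum_k\zeta_k^{(n)}\ell_k$, where $\ell_k$ comes from the slice $\sigma_n=k$. Then $\ell_0=\dots=\ell_p$. If these vanish, each nonempty slice is a line by induction, so only one slice is nonempty. Otherwise each slice contains exactly one word. There are no two-term relations, so these words form a line and their coefficients agree. ∎

For such a point we call $\Lambda=\{\pm\lambda_\sigma\}$ *admissible of order $D$*. By (c), the numbers $\pm\lambda_\sigma$ are nonzero and distinct. Multiplying any $\zeta^{(i)}$ by a nonzero rational preserves admissibility.

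### Reduction to an ODE

The resonant system for $a=(a_\lambda)_{\lambda\in\Lambda}$, with $a_{-\lambda}=\bar a_\lambda$, is
$$\dot a_\lambda=\mathcal R_\lambda(a):=i\lambda\sum_{\substack{\lambda_1+\dots+\lambda_p=\lambda\\ \lambda_1^3+\dots+\lambda_p^3=\lambda^3}}a_{\lambda_1}\cdots a_{\lambda_p}.\tag{2}$$
Put $\|a\|_s^2=\sum|\lambda|^{2s}|a_\lambda|^2$. The system conserves $\|a\|_0$. It is invariant under $a(\tau)\mapsto\bar a(-\tau)$ and $a(\tau)\mapsto ha(h^{p-1}\tau)$. Dilating $\Lambda$ only changes the unit of time.

Write $b_\sigma=a_{\lambda_\sigma}$ and $I_\sigma=|b_\sigma|^2$. By (c), the frequencies in a term of (2) either cancel in pairs or come from a line. Therefore
$$\dot b_\sigma=i\,p!\,\lambda_\sigma\Big(h_\sigma b_\sigma+\sum_{\text{lines }\alpha\ni\sigma}\ \prod_{\sigma'\in\alpha\setminus\sigma}\bar b_{\sigma'}\Big).\tag{3}$$
For even $p$ we have $h_\sigma=0$. For $p=2q+1$, the multinomial theorem shows that $h_\sigma$ is the coefficient of $y^q$ in
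$$\mathcal I'(yI_\sigma)\prod_{\sigma'\ne\sigma}\mathcal I(yI_{\sigma'}),\qquad \mathcal I(y)=\sum_{j\ge0}\frac{y^j}{(j!)^2}.\tag{4}$$
The subspace of vectors supported in a set $S$ of words is invariant if every line not contained in $S$ has at least two words outside $S$.

**Proposition 5.** *Let $p,s$ be as in Theorem 2. For all $D\geq p+1$ and $\delta,K>0$, there are an admissible $\Lambda\subset\mathbb Z$ of order $D$, a solution of (2), and $\tau_*>0$ with $\|a(0)\|_s<\delta$ and $\|a(\tau_*)\|_s>K$.*

By the symmetries, it suffices to find rational admissible sets and solutions for which the ratio of the values of $\|a\|_s$ at two times is arbitrarily large. We do this in Sections 3 and 4.

**Proof of Theorems 2 and 3.** Take $a$ from Proposition 5 and consider $\mathcal LU=\pm\mu\,\partial_x(U^p)$ with $\mu>0$ small. For the minus sign replace $a$ by $\bar a$. Let
$$V=\sum a_\lambda(\mu t)e^{i(\lambda x+\lambda^3t)}.$$
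By (2) and Lemma 4(b),
$$\pm\mu\,\partial_x(V^p)-\mathcal LV=\mu\sum_{\omega\ne\ell^3}c_{\ell,\omega}(\mu t)e^{i(\ell x+\omega t)},$$
a finite sum with smooth coefficients. Divide each term by $i(\omega-\ell^3)$ and add the result to $V$. This gives an approximate solution $V+O(\mu)$ with residual $O(\mu^2)$.

Let $U$ be the exact solution with the same initial data, and let $e$ be the difference. For an integer $k\ge\max(2,s)$, the usual energy estimate gives
$$\tfrac d{dt}\|e\|_{H^k}\le C\mu\|e\|_{H^k}+C\mu^2$$
as long as $\|e\|_{H^k}\le1$. Hence $\|U(t)\|_{H^s}=\|a(\mu t)\|_s+O(\mu)$ for $0\le t\le\tau_*/\mu$. For small $\mu$, conservation of energy bounds $U$ in $H^1$ for all time, so $U$ is global.

For an integer $N$, the function $u=hU(N^3t,Nx)$ solves (1) if $\mu=h^{p-1}N^{-2}$. Taking $h=N^{-s}$ with $N$ large proves Theorem 2.

For Theorem 3, suppose $C\geq1$ works. Take $\delta=1/(2C)$, $K=1$ and $h=1/N$. For large $N$ we have $\|u(0)\|_{H^1}\le1$. At time $\tau_*N^2$ the assumed bound gives $N^{s-1}\le\frac12N^{s-1}+O(N^{2\beta})$, a contradiction. ∎

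## 3. Even powers

Choose $b>1>c>0$ with
$$b+(p-2)c=b^3+(p-2)c^3=2.$$
They exist by the intermediate value theorem on $0<c<1/(p-2)$. Take an admissible set with every $\zeta^{(i)}$ close to $(1,1,-b,-c,\dots,-c)$.

Define the generations
$$G_j=\{0,1\}^j\times\{2,\dots,p\}^{n-j},\qquad 0\le j\le n.$$
Their union supports an invariant subspace. The lines it contains fall into layers $j=1,\dots,n$. A line of layer $j$ has $p-1$ *parents* in $G_{j-1}$ and two *children* in $G_j$. Each $\sigma\in G_j$ is a child of one line $\alpha$ if $j\geq1$, and a parent of one line $\beta$ if $j<n$.

On $G_j$ the sign of $\lambda_\sigma$ is $(-1)^{n-j}$. Put $b_\sigma=e^{i\chi_j}|\lambda_\sigma|^{1/2}x_\sigma$ there, choosing the phases successively so that $ie^{-i((p-1)\chi_{j-1}+2\chi_j)}=(-1)^{n-j}$. For real $x$, (3) becomes
$$\dot x_\sigma=C_\alpha\prod_{\sigma'\in\alpha\setminus\sigma}x_{\sigma'}-C_\beta\prod_{\sigma'\in\beta\setminus\sigma}x_{\sigma'},\tag{5}$$
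where $C_\alpha=p!\prod_{\sigma\in\alpha}|\lambda_\sigma|^{1/2}$ and absent terms are omitted. The constants differ within a layer, so the members of a generation do not move together.

**Lemma 6.** *System (5) has solutions that start arbitrarily close to $\mathbf 1_{G_0}$ and later pass arbitrarily close to $\mathbf 1_{G_n}$.*

*Proof.* We fix a small $\gamma>0$ and let $A\to\infty$. Put $t_0=0$ and $t_j=t_{j-1}+\gamma^jA$ for $j\le n+1$. Layer $j$ will make its transfer near time $t_j$.

For a line $\alpha$ of layer $j$, introduce an unknown $\theta_\alpha>0$ and set
$$\epsilon_\alpha=e^{-C_\alpha\gamma^jA},\qquad \xi_\alpha=\epsilon_\alpha^2\sinh^2\theta_\alpha,\qquad d_\alpha=1-\xi_\alpha .$$
Let $y_\sigma=\epsilon_\alpha\cosh\theta_\alpha$ for one child of $\alpha$ and $y_\sigma=\epsilon_\alpha\sinh\theta_\alpha$ for the other. Let $y_\sigma=1$ on $G_0$. Set $x_\sigma=(y_\sigma^2-\xi_\beta)^{1/2}$ if $\sigma$ is a parent of $\beta$, and $x_\sigma=y_\sigma$ on $G_n$. Solve
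$$\dot\theta_\alpha=C_\alpha\prod_{\text{parents}}x_\sigma\prod_{\text{children}}\frac{x_\sigma}{y_\sigma}.$$
Then $\dot\xi_\alpha=2C_\alpha\prod_{\sigma\in\alpha}x_\sigma$, so $x$ solves (5) while it is positive.

Choose the initial values layer by layer, so that $0<\theta_\beta(0)\le y_\sigma(0)$ for all parents $\sigma$ of $\beta$. Then $x(0)>0$ and $x(0)\to\mathbf 1_{G_0}$. We work on the maximal initial subinterval of $[0,t_{n+1}]$ on which $x>0$. There $\theta,\xi,y$ increase, and induction on the layer gives $y_\sigma^2\le1+e^{-c_0A}$ for some $c_0>0$. Below, $\eta>0$ is arbitrary but fixed.

*Step 1: no transfer occurs early.* For $\alpha$ in layer $j$,
$$\theta_\alpha(t)\le C_\alpha(t-t_{j-1})_++o(A).$$
Consequently $\epsilon_\alpha e^{\theta_\alpha}$ is exponentially small in $A$ for $t\le t_j-\eta A$. This follows by induction on $j$: the parents are always at most $1+o(1)$, and they are $o(1)$ before $t_{j-1}-\eta A$.

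*Step 2: no mode is drained early.* Let $\sigma\in G_j$ be a parent of $\beta$. Since $y_\sigma$ is nondecreasing, $\theta_\beta\lesssim Ay_\sigma$. Also $\xi_\beta^{1/2}\le\theta_\beta\epsilon_\beta e^{\theta_\beta}$. Step 1 now gives
$$x_\sigma/y_\sigma=1-o(1)\qquad\text{for }t\le t_{j+1}-\eta A.\tag{6}$$

*Step 3: a lower bound for $d_\alpha$.* Let $\kappa=2/(p-3)$ and let $\alpha$ lie in layer $j$. We have
$$-\dot d_\alpha\le3C_\alpha(d_\alpha+e^{-c_0A})^{(p-1)/2}.$$
Moreover $d_\alpha\ge\frac12$ until time $t_j-\gamma^{j+1}A$, and at most $3\gamma^{j+1}A$ time remains after that. Integrating gives
$$d_\alpha\ge B_1(\gamma^{j+1}A)^{-\kappa}\tag{7}$$
throughout, with $B_1>0$ independent of $\gamma$.

*Step 4: each transfer occurs on time.* We claim that for $\alpha$ in layer $j$, $d_\alpha=o(1)$ when $t\ge t_j+\eta A$, and
$$d_\alpha\le B_2(\gamma^{j+1}A)^{-\kappa}\qquad\text{for }t\ge t_j+\tfrac12\gamma^{j+1}A,\tag{8}$$
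with $B_2$ independent of $\gamma$. We choose $\gamma$ so that $B_2\gamma^\kappa\le B_1/2$.

Assume the claim for layer $j-1$. By (7) and (8), each parent of $\alpha$ satisfies
$$x_\sigma^2\ge d_\alpha-B_2(\gamma^jA)^{-\kappa}\ge d_\alpha/2\qquad\text{for }t\ge t_{j-1}+\tfrac12\gamma^jA.\tag{9}$$
For $j=1$ this holds because $x_\sigma^2=d_\alpha$.

On $[t_{j-1}+\eta A,\,t_j-\eta A]$ the parents equal $1-o(1)$, so (6) gives $\dot\theta_\alpha=C_\alpha-o(1)$. Since $\eta$ is arbitrary, $\xi_\alpha(t_j)\ge e^{-o(A)}$.

On $[t_j,t_j+\frac12\gamma^{j+1}A]$, (6) and (9) give $\dot\xi_\alpha\ge c_1\xi_\alpha d_\alpha^{(p-1)/2}$, where $c_1>0$ depends only on $p$ and $C_\alpha$. Thus $\xi_\alpha$ reaches $\frac12$ within time $o(A)$. After that, $d_\alpha\lesssim(t-t_j-o(A))^{-\kappa}$ on this interval. Since $d_\alpha$ decreases, the claim follows.

By (6), (7) and (9), no $x_\sigma$ can reach zero. The solution therefore exists up to $t_{n+1}$. At that time every $d_\alpha$ is $o(1)$, so $x(t_{n+1})\to\mathbf 1_{G_n}$. ∎

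We have $\|a\|_s^2=2\sum|\lambda_\sigma|^{2s+1}x_\sigma^2$. The ratio of its values at $\mathbf 1_{G_0}$ and $\mathbf 1_{G_n}$ can be made arbitrarily close to $\psi(s)^n$, where
$$\psi(s)=\tfrac12\big(b^{2s+1}+(p-2)c^{2s+1}\big).$$
The function $\psi$ is strictly convex and $\psi(0)=\psi(1)=1$. So $\psi(s)\ne1$ for $s\ne0,1$. Taking $n$ large proves Proposition 5 for even $p$.

## 4. Odd powers

Let $p=2q+1\geq5$. Fix a large $\Gamma$, let $R\to\infty$, and put $n=\lfloor\Gamma R^3\rfloor$. Constants may depend on $\Gamma$.

**The ladder.** Let $(\varphi_2,\dots,\varphi_p)$ be the positive multiple of $(p-2,-1,\dots,-1)$ with $\sum\varphi_i^3=3$. The point
$$\big(1,\,-1-\delta,\ \varphi_2/R+\delta,\ \varphi_3/R,\dots,\varphi_p/R\big)$$
lies in $\mathcal C$ for some $\delta=R^{-3}(1+o(1))$. Take an admissible set with each $\zeta^{(j)}$ within $R^{-10}$ of this point and with $\zeta^{(j)}_0=1$. Put
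$$K_j=\prod_{i\le j}|\zeta_1^{(i)}|,\qquad f_{j,i}=K_{j-1}\zeta_i^{(j)}\quad(2\le i\le p).$$
Then $K_0=1$, $K_n\to e^\Gamma$, $|f_{j,i}|\asymp1/R$, and $K_j=K_{j-1}+\sum_if_{j,i}$.

Up to sign, these frequencies correspond to the union of the lines $\{1\}^{j-1}\times\{0,\dots,p\}\times\{0\}^{n-j}$. Every other line has at least $p-1$ words outside this union, so the union supports an invariant subspace.

Let $m_i$ be the coefficient of $y^i$ in $\prod_\sigma\mathcal I(yI_\sigma)$. Since $\mathcal I'/\mathcal I=1-y/2+\cdots$, formula (4) gives
$$h_\sigma=m_q+\tilde h_\sigma,\qquad \tilde h_\sigma=-\tfrac12m_{q-1}I_\sigma+\sum_{i=2}^q\gamma_im_{q-i}I_\sigma^i,\tag{10}$$
with absolute constants $\gamma_i$. From now on we index $I$ and $\tilde h$ by frequencies.

Rescale time to remove $p!$, and multiply $a_\lambda$ by $\exp(-i\lambda\int m_q\,d\tau)$ to remove $m_q$. Set
$$c_j=K_j^{-1/2}a_{K_j},\qquad g_j=i\sqrt{K_{j-1}K_j}\prod_ia_{f_{j,i}},\qquad g_0=g_{n+1}=0 .$$
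For $f=f_{j,i}$, the system reads
$$\begin{aligned}\dot c_j&=iK_j\tilde h_{K_j}c_j+g_jc_{j-1}-\bar g_{j+1}c_{j+1},\\ \dot a_f&=if\Big(\tilde h_fa_f+a_{K_j}\bar a_{K_{j-1}}\prod_{i'\ne i}\bar a_{f_{j,i'}}\Big).\end{aligned}\tag{11}$$
It conserves $\sum|c_j|^2$ and each quantity $I_f+f\sum_{l\ge j}|c_l|^2$.

**Initial data.** Take $c(0)=(\eta,0,\dots,0)$ with $0<\eta<1$. Take
$$I_{f_{j,2}}=\rho_jr_j,\qquad I_{f_{j,3}}=\rho_j/r_j,\qquad I_{f_{j,i}}=\rho_j\quad(i\ge4),$$
with $r_j\in[\frac12,2]$. Choose $\rho_j$ and the phases so that
$$g_j(0)=\sqrt{j(n+1-j)}\,/n .$$
Then $\rho_j\lesssim1$ and $\sum\rho_j\asymp n$, so $m_i\asymp n^i$ for $i\le q$. By (10), at time zero,
$$\sum_if_{j,i}\tilde h_{f_{j,i}}=-\frac{m_{q-1}\rho_jK_{j-1}}{2R}\Big(\varphi_2(r_j-1)+\varphi_3(r_j^{-1}-1)+o(1)\Big).$$
Since $\varphi_2>0>\varphi_3$, this has opposite signs on the faces $r_j=\frac12$ and $r_j=2$. By the Poincaré–Miranda theorem, we can choose $(r_j)$ so that all $n$ of these sums vanish at time zero.

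**Evolution.** The conserved quantities give $\sum|c_j|^2=\eta^2$ and $|I_f(\tau)-I_f(0)|\lesssim\eta^2/R$. Hence $m_i$ changes by $O(n^i\eta^2/R)$, and (10) gives
$$|\tilde h_f(\tau)-\tilde h_f(0)|\lesssim n^{q-1}\eta^2/R,\qquad|\tilde h_{K_j}|\lesssim n^{q-1}\eta^2 .$$
By (11) and the choice of the $r_j$,
$$|\dot g_j|\lesssim n^{q-1}\eta^2R^{-2}+\eta^2R^{-1}\lesssim n^{q-1}\eta^2R^{-2}.$$
So for $0\le\tau\le\pi n/2$, the matrix in the equation for $c$ is within $O(n^q\eta^2R^{-2})$, in operator norm, of that of
$$\dot c_j=g_j(0)c_{j-1}-g_{j+1}(0)c_{j+1}.$$
This is the perfect transfer chain of [CDEL]. Its flow is unitary, and its solution with our data is
$$c_j=\eta\binom nj^{1/2}\cos^{n-j}(\tau/n)\sin^j(\tau/n).$$
By Duhamel's formula, the true solution satisfies $c_n(\pi n/2)=\eta\,(1+O(R^{3q+1}\eta^2))$.

The condition $s>(3p+5)/4$ allows us to choose $R^{3-2s}\ll\eta^2\ll R^{-3q-1}$. Then
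$$\|a(0)\|_s^2=(2+o(1))\eta^2,\qquad\|a(\pi n/2)\|_s^2\ge(2-o(1))e^{(2s+1)\Gamma}\eta^2 .$$
Since $\Gamma$ is arbitrary, Proposition 5 follows. ∎

## 5. Transfer on an arbitrary background

Let $p=4$ and $\frac12\le s<\frac8{15}$. Replacing $u$ by $-u$ if necessary, we take the plus sign in (1).

**Proposition 7.** *Let $f$ be a real mean-zero trigonometric polynomial. Let $\Lambda\subset\mathbb Z$ be admissible of order $D=4^{7001}$, and let $a^0$ solve (2) on $[0,\tau_*]$. For large primes $N$ there are smooth mean-zero solutions $u_N$ of (1) such that, with $T=\tau_*N^{3s-1}$,*
$$\|u_N(0)-f\|_{H^s}\to\|a^0(0)\|_s,\qquad\liminf\|u_N(T)\|_{H^s}\ge\|a^0(\tau_*)\|_s .$$

**Proof of Theorem 1.** By global well-posedness [BW], the set of data in $H^s_0$ with $\sup_{t\ge0}\|u(t)\|_{H^s}>K$ is open. By Propositions 5 and 7 it is dense. Intersect these sets over $K\in\mathbb N$. ∎

It remains to prove Proposition 7. The low frequencies may be unstable, so we do not compare them with the solution issued from $f$. We show only that they remain smooth.

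### 5.1 Scales

Set
$$\epsilon=N^{-s},\qquad\nu=N\epsilon^3,\qquad L=N^{0.3},\quad L_1=N^{0.31},\quad M_1=N^{0.6},\quad M_2=N^{0.65}.$$
Then $T=\tau_*/\nu$ and $M_1^{-1}\le\epsilon\le N^{-1/2}$. The assumption $s<\frac8{15}$ means that $T\lesssim N^{0.6-\delta_0}$ for some $\delta_0>0$. Implicit constants are independent of $N$.

Let $P_{\le B}$ and $P_{>B}$ be the sharp Fourier projections. With $r=1001$, we use two algebra norms:
$$\|g\|_{\mathcal A}=\sum|\hat g(k)|,\qquad\|g\|_{\mathcal H}=\|g\|_{H^1}+L^{1-r}\|g\|_{H^r}.$$
If $\|g\|_{\mathcal H}\lesssim1$, then
$$\|P_{>L_1}g\|_{H^1}\lesssim N^{-10},\qquad\|P_{>M_2}g\|_{H^1}\lesssim N^{-350},\tag{12}$$
and $\|\partial^jg\|_{\mathcal A}\lesssim L^{j-1/2}$ for $1\le j<r$.

### 5.2 An approximate invariant manifold

A *profile* is a formal finite sum
$$\sum g_{\ell,\omega}(x)E_{\ell,\omega},\qquad E_{\ell,\omega}=e^{i(N\ell x+N^3\omega t)}.$$
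Here each $(\ell,\omega)$ is a sum of at most $D$ pairs $(\lambda,\lambda^3)$ with $\lambda\in\Lambda$, and the coefficients are trigonometric polynomials of degree $O(M_2)$. The norm of a profile is the sum of the norms of its coefficients. Write $E_\lambda=E_{\lambda,\lambda^3}$.

Let $\Pi_0$ extract the term $(\ell,\omega)=(0,0)$, let $\Pi_1$ extract the constant multiples of the $E_\lambda$, and let $\Pi_2=1-\Pi_0-\Pi_1$. By Lemma 4(a), all spatial frequencies in the range of $1-\Pi_0$ have size $\asymp N$.

The operator $\mathcal L$ multiplies $e^{imx}E_{\ell,\omega}$ by $i(N^3\omega-(N\ell+m)^3)$. By Lemma 4(b), this multiplier has size $\gtrsim N^2$ on the range of $\Pi_2$. It has size $\asymp N^3$ when $\omega\ne\ell^3$.

We construct profiles depending polynomially on $a\in\mathbb C^\Lambda$ and a mean-zero trigonometric polynomial $w$. Given $\phi=\phi(w,a)$ in the range of $\Pi_2$, put
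$$v=\sum a_\lambda E_\lambda+\phi,\qquad U=w+\epsilon v,\qquad\mathcal N=\partial_x\big(U^4-4\langle w^3\rangle U\big),$$
$$X=-w_{xxx}+\Pi_0\mathcal N,\qquad\sum Y_\lambda E_\lambda=\epsilon^{-1}\Pi_1\mathcal N .$$
Starting from $\phi_0=0$, define
$$\phi_{j+1}=\mathcal L^{-1}\big(\epsilon^{-1}\Pi_2\mathcal N_j-\phi_j'\cdot(X_j,Y_j)\big).$$
The subscript $j$ refers to the choice $\phi=\phi_j$, and the prime denotes the differential in $(w,a)$. All these operations preserve reality.

**Lemma 8.** *Let $1\le B\le M_2$, and use either norm $\mathcal A$ or $\mathcal H$. If $w$ has degree $O(B)$ and $\|w\|+|a|=O(1)$, then for $0\le j\le7000$,*
$$\|\phi_{j+1}-\phi_j\|\lesssim N^{-1}\big((N+B^3)/N^2\big)^j .$$
*The same bound holds for its derivative in unit directions of degree $O(B)$.*

*Proof.* We prove the bound for complex $w,a$ and all values of the implied constants in the hypotheses. The statement about derivatives then follows from Cauchy's estimate.

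All the maps are built from boundedly many products and Fourier multipliers, so all coefficients have degree $O(B)$. For bounded $\phi$ we have $X=O(B^3)$, while $Y$ and $\epsilon^{-1}\Pi_2\mathcal N$ are $O(N)$. All three are Lipschitz in $\phi$ with constant $O(N)$. In particular $\phi_1=O(1/N)$.

If $\phi_j-\phi_{j-1}$ and its differential are $O(\rho)$, subtracting consecutive defining equations gives $\phi_{j+1}-\phi_j=O(N^{-2}(N+B^3)\rho)$. ∎

From now on $\phi=\phi_{7000}$. With $B=M_2$, the lemma gives $\phi,\phi'=O(1/N)$, $Y'=O(N)$, and
$$\epsilon\big(\mathcal Lv+v'\cdot(X,Y)\big)=(1-\Pi_0)\mathcal N+O(N^{-345}).\tag{13}$$

**Lemma 9.** *Suppose $w$ has degree at most $L_1$ and $\|w\|_{\mathcal A}+|a|=O(1)$. Put $V=4w^3-4\langle w^3\rangle$ and $\mathcal V=\partial_x^{-1}V$. Then*
$$v=\sum a_\lambda\Big(1+\frac{\mathcal V}{3iN\lambda}\Big)E_\lambda+O(N^{-2}),\qquad Y=\nu\mathcal R(a)+O(N^{-1}).$$

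*Proof.* Lemma 8 with $B=L_1$ gives $\phi=\phi_1+O(N^{-2})$. With $v_0=\sum a_\lambda E_\lambda$,
$$\phi_1=\mathcal L^{-1}\Pi_2\partial_x\big(Vv_0+6\epsilon w^2v_0^2+O(\epsilon^2)\big).$$
Every nonzero harmonic of $v_0^2$ has $\omega\ne\ell^3$, and $\epsilon^2\le1/N$. So the last two terms contribute $O(N^{-2})$. The first gives the formula for $v$, because for $K=N\lambda$,
$$\frac{K+m}{K^3-(K+m)^3}=-\frac1{3Km}+O(N^{-2}).$$

Next, $Y_\lambda/(iN\lambda)$ is the mean of the coefficient of $E_\lambda$ in
$$Vv+6\epsilon w^2v^2+4\epsilon^2wv^3+\epsilon^3v^4 .$$
Each of the first three terms contributes $O(N^{-2})$. For the first, use $\langle V\rangle=\langle V\mathcal V\rangle=0$. For the second, no product $E_{\lambda'}E_{\lambda''}$ equals $E_\lambda$. For the third, use $\langle w\rangle=0$. The last term gives $\nu\mathcal R(a)$, up to the stated error. ∎

The quantity $\mu=\epsilon^2\|a^0(\tau)\|_0^2$ does not depend on $\tau$. Write
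$$\Pi_0\mathcal N=\partial_x\big(w^4+6\mu w^2-4\langle w^3\rangle w\big)+F_0(w,a),$$
where
$$F_0=\partial_x\Pi_0\big(6w^2(\epsilon^2v^2-\mu)+4\epsilon^3wv^3+\epsilon^4v^4\big).$$
If $w$ has degree at most $M_2$, $\|w\|_{\mathcal H}\lesssim1$, and $|a-a^0(\tau)|\le N^{-0.4}$ for some $\tau$, then
$$\|F_0\|_{\mathcal H}\lesssim M_2(\epsilon^2N^{-0.4}+\epsilon^3)\lesssim N^{-0.75}.\tag{14}$$

### 5.3 Decomposition of the solution

Let $u_N$ be the global smooth solution with initial data $f+\epsilon v(f,a^0(0))|_{t=0}$. The first assertion of Proposition 7 holds since $\phi=O(1/N)$. Conservation of mass and energy, with the Gagliardo–Nirenberg inequality, gives $\|u_N(t)\|_{H^1}\lesssim N$.

We now define $w(t)$, $a(t)$ and a shift $\xi(t)$. Write
$$u(t,x)=u_N(t,x-\xi(t)),\qquad c=4\langle w^3\rangle,\qquad w_2=P_{\le M_2}w.$$
The maps $v,U,\mathcal N,X,Y,F_0$ are henceforth evaluated at $(w_2,a)$. Put
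$$\mathcal G=\partial_x(w^4+6\mu w^2-cw)+F_0,$$
and solve
$$\dot\xi=c,\qquad\dot a=Y,\qquad\mathcal Lw=P_{\le M_1}\partial_x(u^4-cu)+P_{>M_1}\mathcal G,\tag{15}$$
with initial values $(\xi,a,w)=(0,a^0(0),f)$.

For fixed $N$, this is a generalized KdV equation with a translation term and smooth finite-rank terms, coupled to an ODE. The standard energy method gives a smooth solution, which continues as long as $\|w\|_{H^r}+|a|$ stays bounded. The mean of $w$ remains zero.

Since $\mathcal Lu=\partial_x(u^4-cu)$, we have $P_{\le M_1}(u-w)=0$. Thus the error
$$z=u-w-\epsilon v$$
satisfies $P_{\le M_1}z=0$ and $z(0)=0$. From here on, $\|\cdot\|$ denotes the $L^2$ norm.

We argue by continuity. Assume that on an initial subinterval of $[0,T]$,
$$\|w\|_{\mathcal H}\le R,\qquad|a(t)-a^0(\nu t)|\le N^{-0.4},\qquad\|z\|\le N^{-320},\tag{16}$$
where $R=R(f)$ is fixed below. We shall strictly improve all three bounds for large $N$.

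**The amplitudes.** By (12), replacing $w_2$ by $w_1=P_{\le L_1}w$ changes $Y$ by $O(N^{-9})$. Lemma 9 gives $\dot a=\nu\mathcal R(a)+O(1/N)$. By Gronwall's inequality,
$$|a(t)-a^0(\nu t)|\lesssim T/N=o(N^{-0.4}).$$

**Equations for $w$ and $z$.** Since $\|z\|_{H^1}\lesssim N$, interpolation gives $\|z\|_\infty\lesssim N^{-159}$. Put
$$W=4U^3-c+6U^2z+4Uz^2+z^3 .$$
Write $\simeq$ for equality up to $O(N^{-340})$ in $L^2$. By (12),
$$\partial_x(u^4-cu)\simeq\mathcal N+\partial_x(Wz),\qquad\mathcal G\simeq\Pi_0\mathcal N .$$
Hence $F_1:=\mathcal Lw-\mathcal G$ has frequencies at most $M_1$ and satisfies $F_1\simeq P_{\le M_1}\partial_x(Wz)$. It follows that
$$\|F_1\|_{\mathcal H}\lesssim M_1^2N^{300}N^{-320}\le N^{-1},\qquad \|F_1\|_{\mathcal A}\lesssim M_1^{3/2}\|z\|+N^{-339}.$$
With (14), we obtain
$$\mathcal Lw=\partial_x(w^4+6\mu w^2-cw)+F,\qquad\|F\|_{\mathcal H}\lesssim N^{-0.75}.\tag{17}$$

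Since $\|\Pi_0\mathcal N\|_{\mathcal H}\lesssim M_2$, (12) gives $P_{>M_2}\Pi_0\mathcal N\simeq0$. Thus $\partial_tw_2\simeq X+F_1$, with an error of degree $O(M_2)$. Insert this into (13), using $\phi'=O(1/N)$ in the norm $\mathcal A$ and $\epsilon N^{-1}M_1^{3/2}\le\nu$. Subtracting the equations for $w$ and $\epsilon v$ from the equation for $u$ gives
$$\mathcal Lz=P_{>M_1}\partial_x(Wz)+G,\qquad\|G\|\lesssim\nu\|z\|+N^{-340}.\tag{18}$$

### 5.4 The background stays smooth

By (17), the quantities $\langle w^2\rangle$ and $\langle\frac12w_x^2+\frac15w^5+2\mu w^3\rangle$ change by $O(TN^{-0.75})=o(1)$. The Gagliardo–Nirenberg inequality then gives $\|w\|_{H^1}\le R_0(f)$ for large $N$. Set $R=R_0+1$. It remains to show that $\|w\|_{H^r}=o(L^{r-1})$.

We use the following standard facts about the Bourgain spaces $Y^{s'}(I)$, for short intervals $I$ and $s'\ge1$; see [B1], [I1] and [OS, Proposition 1 and Lemma 2].

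- The solution of $\mathcal Lg=F$ satisfies $\|g\|_{Y^{s'}}\lesssim\|g(t_0)\|_{H^{s'}}+\|F\|_{L^2_IH^{s'}}$.
- For mean-zero $w$, the Duhamel integral of $\partial_x(w^4+6\mu w^2-4\langle w^3\rangle w)$ has $Y^{s'}$ norm at most $C|I|^\theta(\|w\|_{Y^1}+\|w\|_{Y^1}^3)\|w\|_{Y^{s'}}$, for some $\theta>0$.
- $Y^\delta(I)\subset L^6(I\times\mathbb T)$ for every $\delta>0$.

Apply these to (17), first with $s'=1$ and then with $s'=j+\delta$. On every subinterval $I$ of length at most one,
$$\|\partial^jw\|_{L^6(I\times\mathbb T)}\lesssim L^{j-1+\delta},\qquad1\le j\le r-1.\tag{19}$$

We next construct a modified energy of the kind introduced in [PTV]. For a polynomial $Q$, write
$$\mathcal S_n[Q]=\sum_{k_1+\dots+k_n=0}Q(k)\prod\hat w(k_i).$$
A symmetric homogeneous polynomial of odd degree lies in the ideal generated by the odd elementary symmetric polynomials $e_1,e_3,\dots$. On $e_1=0$ we have $\sum k_i^3=3e_3$. In five variables we can therefore write, on $e_1=0$,
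$$\sum k_i^{2r+1}=Q\sum k_i^3+e_5Q_5,$$
with $Q,Q_5$ symmetric and homogeneous of degrees $2r-2$ and $2r-4$.

Let $\mathcal E=\|\partial^rw\|^2+\frac25\mathcal S_5[Q]$. Apart from the terms containing $\mu$ or $F$, differentiation along (17) gives
$$\dot{\mathcal E}=-\tfrac{2i}5\mathcal S_5[e_5Q_5]+i\mathcal S_8[Q_8],$$
where $Q_8$ is symmetric and homogeneous of degree $2r-1$. By the same observation about odd degrees, $Q_8$ is a sum of products of three distinct variables with polynomials of degree $2r-4$.

On $e_1=0$, a homogeneous polynomial of degree $2h$ is a combination of monomials with all exponents at most $h$; this is integration by parts. So the three multilinear expressions above are sums of integrals of products of derivatives of $w$ of order at most $r-1$. Their structure is as follows.

| Expression | Total number of derivatives | Differentiated factors |
|---|---|---|
| $\mathcal S_5[Q]$ | $2r-2$ | at least 2 |
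| $\mathcal S_5[e_5Q_5]$ | $2r+1$ | 5 |
| $\mathcal S_8[Q_8]$ | $2r-1$ | at least 3 |

In the first row, put two differentiated factors in $L^2$. In the other rows, apply (19) to five and three factors respectively. Bound the remaining factors by $\|\partial^jw\|_\infty\lesssim L^j$. This gives $\mathcal S_5[Q]=O(L^{2r-4})$, and shows that the other two expressions contribute $O(L^{2r-4+5\delta})$ per unit time.

By the usual energy estimate, the terms of $\dot{\mathcal E}$ containing $\mu$ or $F$ are bounded by
$$C\big(\mu(1+\|w_x\|_\infty)+\|F\|_{\mathcal H}\big)L^{2r-2}\lesssim N^{-0.75}L^{2r-2}.$$
For the part coming from $\mathcal S_5[Q]$, put the factor containing $\mu$ or $F$ in $L^2$ and the others in $L^\infty$. Consequently
$$L^{2-2r}\|\partial^rw(t)\|^2\lesssim o(1)+T\big(L^{-2+5\delta}+N^{-0.75}\big)=o(1)$$
if $\delta$ is small. This improves the first bound in (16).

### 5.5 The error stays small

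Here we use that $N$ is prime.

**Lemma 10.** *Let $\lambda,\lambda'\in\Lambda$ with $\lambda+\lambda'\ne0$. Suppose $m,k,k'$ are integers with $0<|m|\le L_1$ and $N\lambda+N\lambda'+m+k+k'=0$. Then*
$$\Omega=(N\lambda)^3+(N\lambda')^3+m^3+k^3+k'^3$$
*satisfies $|\Omega|\gtrsim N+|k|+|k'|$.*

*Proof.* Put $\ell=\lambda+\lambda'$, $b=\lambda-\lambda'$ and $j=N\ell+m$. Expanding gives
$$4\ell^3\Omega=3j\ell J+O(|m|^3),\qquad J=b^2j^2-N\ell m(\ell^2+3b^2)-\ell^2(k-k')^2 .$$
This proves the claim when $|k-k'|\gg N$. Since $|m|^3\le N^{0.93}$, in the remaining case it suffices to show that $J\ne0$.

Suppose $J=0$. Reducing modulo the prime $N$ gives $\pm\ell(k-k')=bm+tN$ for an integer $t=O(1)$. Substituting back,
$$N(t^2-b^2\ell^2)=-m\big(2bt+\ell(\ell^2+b^2)\big).$$
The right side is $o(N)$, so both sides vanish. Thus $t=\pm b\ell$ and $\ell^2+b^2\pm2b^2=0$. This forces $\ell^2=b^2$, that is, $\lambda\lambda'=0$, a contradiction. ∎

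Let $V,\mathcal V$ be as in Lemma 9, formed from $w_1=P_{\le L_1}w$. By that lemma and (12),
$$4U^3-c=V+W_1+W_2+W_3,$$
where
$$W_1=12\epsilon w_1^2\sum a_\lambda\Big(1+\frac{\mathcal V}{3iN\lambda}\Big)E_\lambda,\qquad W_2=12\epsilon^2w_1\sum_{\lambda+\lambda'\ne0}a_\lambda a_{\lambda'}E_\lambda E_{\lambda'},$$
and $\|\partial_xW_3\|_\infty\lesssim N\epsilon^3+\epsilon^2L^{1/2}+\epsilon/N\lesssim\nu$. Also $\|W-V\|_\infty\lesssim\epsilon$.

From (17) and the identity $\mathcal L(g^3)=3g^2\mathcal Lg+18gg_xg_{xx}+6g_x^3$,
$$\|\mathcal Lw_1\|_{\mathcal A}\lesssim L_1,\qquad\|\partial_tw_1\|_{\mathcal A}\lesssim N,\qquad\|\mathcal LV\|_{\mathcal A}\lesssim L^2=M_1.\tag{20}$$

Put $\rho=\|z\|+N^{-339}$ and $Z=\partial_x^{-1}z$. Then $\|Z\|\le\|z\|/M_1$, and (18) gives $\|\mathcal LZ\|\lesssim\rho$. Integrating by parts in (18) and using the smallness of $\|z\|_\infty$,
$$\tfrac d{dt}\|z\|^2=\big\langle z^2\,\partial_x(V+W_1+W_2)\big\rangle+O(\nu\rho^2).\tag{21}$$
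We show that each of the three terms equals, up to $O(\nu\rho^2)$, the time derivative of a quantity of size $o(1)\|z\|^2$.

**The term $V$.** This follows from (20), from $M_1^{-1}\le\nu$, and from the identity
$$\tfrac d{dt}\langle VZ^2\rangle=-3\langle V_xz^2\rangle+\langle Z^2\mathcal LV\rangle+2\langle VZ\,\mathcal LZ\rangle .$$

For the other two terms, given $g=\sum g_{j,\theta}(t)e^{i(jx+\theta t)}$, define
$$Q_g(y,y')=\sum\frac{j\,g_{j,\theta}\,e^{i\theta t}}{\Omega}\,\hat y(k)\hat y'(k'),\qquad\Omega=\theta+k^3+k'^3.$$
The sum is over $j+k+k'=0$ with $|k|,|k'|>M_1$. If $P_{\le M_1}y=0$, then
$$\tfrac d{dt}Q_g(y,y)=\langle g_xy^2\rangle+Q_{\dot g}(y,y)+2Q_g(\mathcal Ly,y),\tag{22}$$
where $\dot g$ has coefficients $\dot g_{j,\theta}$.

**The term $W_1$.** Take $j=N\lambda+m$ and $\theta=(N\lambda)^3$, where $|m|\lesssim L_1$. By (20), $\sum|g_{j,\theta}|\lesssim\epsilon$ and $\sum|\dot g_{j,\theta}|\lesssim\epsilon N$.

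We have $\Omega=3jkk'+O(N^2L_1)$ and $|kk'|\gtrsim NM_1$. Hence $|j/\Omega|\lesssim1/|kk'|$. By Cauchy–Schwarz, $Q_{W_1}(z,z)=o(1)\|z\|^2$, and the last two terms of (22) are $O(\epsilon\rho^2/M_1)$.

**The term $W_2$.** Take $j=N(\lambda+\lambda')+m$ and $\theta=N^3(\lambda^3+\lambda'^3)+m^3$. Here $m\ne0$, because $w_1$ has mean zero. By (20), $\sum|g_{j,\theta}|\lesssim\epsilon^2$ and $\sum|\dot g_{j,\theta}|\lesssim\epsilon^2L_1$. Lemma 10 gives
$$|Q_{W_2}(y,y')|\lesssim\epsilon^2\|y\|\|y'\|,\qquad|Q_{W_2}(y_x,y')|\lesssim N\epsilon^2\|y\|\|y'\| .$$

We apply (22) to the corrected function
$$y=z-\tfrac13P_{>M_1}(\mathcal VZ),$$
which satisfies $\|y-z\|\lesssim\|z\|/M_1$. Since
$$\mathcal L(\mathcal VZ)=3\partial_x(Vz)+Z\,\mathcal L\mathcal V+\mathcal V\,\mathcal LZ,$$
(18) and (20) give
$$\mathcal Ly=P_{>M_1}\partial_x\big((W-V)z\big)+O_{L^2}(\rho).$$
Therefore
$$\tfrac d{dt}Q_{W_2}(y,y)=\langle z^2\partial_xW_2\rangle+O\Big(\big(N\epsilon^2M_1^{-1}+\epsilon^2L_1+N\epsilon^3\big)\rho^2\Big).$$
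The error is $O(\nu\rho^2)$, and $Q_{W_2}(y,y)=O(\epsilon^2\|z\|^2)$.

Subtract the three corrections from $\|z\|^2$. By (21), the result equals $(1+o(1))\|z\|^2$ and has derivative $O(\nu\rho^2)$. Since $z(0)=0$ and $\nu T=\tau_*$, Gronwall's inequality gives $\|z\|\lesssim N^{-339}$. This improves the last bound in (16).

### 5.6 Conclusion

The bounds (16) thus hold on all of $[0,T]$. From $u=w+\epsilon v+z$ and (12),
$$|\hat u_N(T,N\lambda)|=N^{-s}\big(|a^0_\lambda(\tau_*)|+o(1)\big),\qquad\lambda\in\Lambda .$$
This proves Proposition 7, and with it Theorem 1. ∎
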